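\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[round]{natbib}
\usepackage{times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\op}{{\rm op}}
\newcommand{\g}{\gamma}
\newcommand{\cond}[2]{\par\medskip\noindent{\bf #1:} {\it #2}\par\medskip}

\begin{document}

\begin{center}
{\Large\bf A Sublinear Factor for Entrywise $\ell_1$ Low Rank Approximation\\[1mm]
with No Increase in Rank}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the approximation of a matrix by one of rank $k$ under the sum of absolute errors.
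We develop a deterministic algorithm, running in time polynomial in $k$ and the dimensions,
whose output has rank at most $k$ and error within a factor $O(k^{3/4})$ of the optimum.
Earlier polynomial time algorithms either lose a factor ${\rm poly}(k)$ or return a matrix of
larger rank. The algorithm truncates a reweighted singular value decomposition slightly above
rank $k$, and then removes the surplus directions one at a time by linear programming. For the
entrywise $\ell_p$ norm, $1<p\le2$, we obtain rank $k$ and a factor $O(k^{2/p-1})$. As an
application, we determine up to constants the minimax mean absolute error for completing a
bounded low rank matrix, from either unquantized or one-bit observations. The rates require
no incoherence, contain no logarithmic factor and are attained in polynomial time.
\end{abstract}

\noindent{\it Keywords: Low rank approximation, Robust principal components, Leverage scores,
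Matrix completion, Minimax rates.}

\section{Introduction}\label{sec:intro}

Fitting a low rank matrix under absolute loss is a standard way to protect principal
components from outliers, with uses in computer vision \citep{ke} and signal processing
\citep{mkp}. Unlike its least squares counterpart, the problem is NP-hard, already at rank one
\citep{gv}. The first algorithm with a guarantee is due to \citet{swz}. It runs in polynomial
time and loses a factor ${\rm poly}(k)\log d$, where $k$ is the target rank and $d$ the number
of columns. Smaller factors have since been obtained in two ways. The first is to spend time
exponential in $k$. This gives a factor $O(k)$ by searching over sets of $k$ columns
\citep{cgk}, and a factor $1+\epsilon$ by the scheme of \citet{ban}; see also \citet{abh} for
$\ell_p$ losses with even $p$. The second is to let the rank of the output exceed $k$. Here
\citet{mw} obtain a factor $\tilde O(\sqrt k)$ with rank $O(k\log k\log d)$ and a factor
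$\tilde O(k)$ with rank $\tilde O(k^2)$, and \citet{wy} treat other losses.

Much less is known when the rank constraint is enforced and the running time must be
polynomial in $k$. For that case \citet{mw} remove the $\log d$ of \citet{swz} and leave a
factor ${\rm poly}(k)$. We are not aware of an earlier algorithm that achieves even $O(k)$.
This is the case addressed here. Specifically, given $Z\in\R^{d_1\times d_2}$,
$1\le k\le d_1\wedge d_2$ and $1\le p\le2$, let
\begin{equation}\label{eq:opt}
{\rm OPT}_p=\min_{\rank M\le k}\|Z-M\|_p,\qquad\text{where}\quad
\|G\|_p=\Big(\sum_{i,j}|G_{ij}|^p\Big)^{1/p}.
\end{equation}
Our main result (Corollary \ref{cor:main}) is that the factor can be made sublinear in $k$.
For every $Z$, a deterministic polynomial time algorithm returns $\hat M$ with
\begin{equation}\label{eq:main}
\rank\hat M\le k\qquad\text{and}\qquad\|Z-\hat M\|_1\le114\,k^{3/4}\,{\rm OPT}_1 .
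\end{equation}
We do not know whether the exponent $3/4$ is optimal.

The first stage of the algorithm also resolves a statistical question. Suppose that $m$ random
entries of a bounded rank $k$ matrix are observed with noise of size $\sigma$, and let
$\delta=k(d_1+d_2)/m$. The usual squared loss theory \citep{klt} bounds the mean absolute error
by about $\sqrt\delta$, even when $\sigma=0$. We show that the minimax rate is
$\delta+\sigma\sqrt\delta$. If each observation is reduced to one bit by comparison with a
known random threshold, the rate is $\delta+\sqrt{\sigma\delta}$.

Section \ref{sec:prelim} describes the procedure. Section \ref{sec:theory} analyzes it under
the assumption that suitable row and column weights are available, and Section
\ref{sec:feasible} computes such weights. Section \ref{sec:app} treats matrix completion. All
proofs are in the Supplement.

\medskip\noindent{\it Notation}: The Frobenius and operator norms are $\|\cdot\|_F$ and
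$\|\cdot\|_\op$, and $\langle G,H\rangle=\sum_{i,j}G_{ij}H_{ij}$. The cut norm $\|G\|_\square$
is the maximum of $x^TGy$ over vectors $x,y$ with entries $\pm1$. For a nonnegative vector $a$
we put $|a|=\sum_ia_i$, $\langle x,y\rangle_{(a)}=\sum_ia_ix_iy_i$ and
$\|x\|_{(a)}^2=\langle x,x\rangle_{(a)}$. We write $D=d_1+d_2$, $x\wedge y=\min\{x,y\}$, and
$\bf1$ for the vector of ones. Singular value decompositions and linear programs are counted as
polynomial time operations carried out exactly. In Sections
\ref{sec:prelim}--\ref{sec:feasible} we assume $2k\le d_1\wedge d_2$. This loses nothing, since
zero rows and columns can be appended to the input and deleted from the output.

\section{Technical Preliminaries and Approximation Procedure}\label{sec:prelim}

Let $\g=1/p-1/2$. Suppose for now that we are given positive weights $a\in\R^{d_1}$ and
$b\in\R^{d_2}$ with $|a|+|b|=1$. Put $A=\diag(a)$, $B=\diag(b)$, and
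$\tilde G=A^{-\g}GB^{-\g}$ for any $d_1\times d_2$ matrix $G$. Let
$\tilde Z=\sum_ls_lu_lv_l^T$ be a singular value decomposition with $s_1\ge s_2\ge\cdots$.
Define the truncations of $Z$ and the leverage scores of the $2k$ leading directions by
\begin{equation}\label{eq:trunc}
L_q=A^\g\Big(\sum_{l\le q}s_lu_lv_l^T\Big)B^\g,\qquad
\ell_i=\sum_{l\le2k}u_{li}^2,\qquad\ell'_j=\sum_{l\le2k}v_{lj}^2 .
\end{equation}

Consider $p=1$. For suitable weights we shall show that $s_{k+j}=O(k/j)\,{\rm OPT}_1$ for
$j\le k$. Truncating at rank $k+h$ then costs a factor $O(k/\sqrt h)$, and most of the loss from
truncating at rank $k$ is due to the last few directions. We therefore take $L_{k+h}$, with
$h=\lceil\sqrt k\rceil$, as a preliminary fit, and choose the remaining $h$ directions
differently.

For a subspace $F\subseteq\R^{d_1}$ with a basis $(f_l)$ that is orthonormal for
$\langle\cdot,\cdot\rangle_{(a)}$, let
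\begin{equation}\label{eq:LF}
L(F)=\sum_lAf_lf_l^TZ .
\end{equation}
This matrix does not depend on the basis and has rank at most $\dim F$. The space
$F_h={\rm span}\{A^{-1/2}u_l:l\le k+h\}$ satisfies $L(F_h)=L_{k+h}$. Deleting a direction $f$
from $F$ changes $L(F)$ by at most $\|Z^Tf\|_1/\|f\|_{(a)}$ in the $\ell_1$ norm. Minimizing
this ratio is not a convex problem, so we normalize one coordinate of $f$ at a time. For
$j=h,h-1,\dots,1$, solve the linear programs
\begin{equation}\label{eq:LP}
f^{(i)}\in\argmin\big\{\|Z^Tf\|_1:\ f\in F_j,\ f_i=1\big\},\qquad i=1,\dots,d_1,
\end{equation}
omitting those that are infeasible. Let $\hat f$ be a solution with the smallest value of
$\|Z^Tf^{(i)}\|_1/\|f^{(i)}\|_{(a)}$, and set
\begin{equation}\label{eq:update}
F_{j-1}=\big\{f\in F_j:\ \langle f,\hat f\rangle_{(a)}=0\big\}.
\end{equation}
Since $\dim F_j=k+j$, the refitted matrix $L(F_0)$ has rank at most $k$. Step $j$ will be shown
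to cost a factor $O(\sqrt{k/j})$. The total factor is thus of order $k/\sqrt h+\sqrt{kh}$, which
explains the choice of $h$ and the exponent in (\ref{eq:main}).

\begin{remark}
Several ingredients have antecedents. Weights that dominate their own leverage scores go back
to \citet{lewis}; see \citet{cp}. Here they are needed on both sides, for singular spaces that
move with the weights. \citet{jo} use a rescaled singular value decomposition to estimate low
rank distributions in $\ell_1$. Programs of the form (\ref{eq:LP}) are used to find sparse
vectors in a subspace by \citet{sww} and \citet{dh}, and the heuristic of \citet{bdb} lowers
the dimension one step at a time by linear programming.
\end{remark}

\section{Theoretical results}\label{sec:theory}

Throughout this section $M$ is any matrix of rank at most $k$, and $E=Z-M$. The procedure has
no access to $M$ or to the starred quantities below.

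\cond{Condition A (on the residual)}{There are $\eta\ge0$ and probability vectors
$a^*\in\R^{d_1}$, $b^*\in\R^{d_2}$ such that $|x^TEy|\le\eta\|x\|_{(a^*)}\|y\|_{(b^*)}$ for all
$x$ and $y$.}

This condition only measures the size of $E$. By the Cauchy--Schwarz inequality it holds with
$\eta=\|E\|_1$, taking for $a^*$ and $b^*$ the row and column sums of $(|E_{ij}|/\eta)$, or any
probability vectors if $E=0$. By Grothendieck's theorem (Theorem \ref{thm:groth}) it also holds
with $\eta=2\|E\|_\square$.

\cond{Condition B (on the preliminary weights)}{The weights $a,b$ and the scores
(\ref{eq:trunc}) satisfy
\[\sum_ia_i^*\frac{\ell_i}{a_i}+\sum_jb_j^*\frac{\ell_j'}{b_j}\le64k .\]}

The choice $(a,b)=(a^*,b^*)/2$, when positive, makes the left side equal to $4k$. Condition B
does not require $(a,b)$ to be close to this choice, and that is what makes it attainable.

\subsection{Approximation in the $\ell_1$ norm}

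We begin with the preliminary fit.

\begin{theorem}[weighted truncation]\label{thm:trunc}
Let $p=1$ and suppose that Condition A holds.\\
(i) If $s_{2k}\le32\eta$, then $\|L_{2k}-M\|_1\le58\sqrt k\,\eta$.\\
(ii) If Condition B holds, then $s_{k+j}\le32k\eta/j$ for $1\le j\le k$, and
\[\|L_{k+h}-M\|_1\le\big(58\sqrt k+32k/\sqrt h\big)\eta\qquad\text{for }1\le h\le k.\]
\end{theorem}

The next result controls the refitting steps.

\begin{theorem}[refitting to rank $k$]\label{thm:refit}
Let $p=1$, $h=\lceil\sqrt k\rceil$, and suppose that Conditions A and B hold. Then
\[\|L(F_j)-L(F_{j-1})\|_1\le8\eta\sqrt{k/j},\qquad j=1,\dots,h.\]
Consequently $\|L(F_0)-M\|_1\le113\,k^{3/4}\eta$.
\end{theorem}

The bound $k/j$ of Theorem \ref{thm:trunc} consists of a factor $\sqrt{k/j}$ for using $a$ in
place of $a^*$, and another for using $b$ in place of $b^*$. The programs (\ref{eq:LP}) treat
the $\ell_1$ norm across columns exactly, and so avoid the second factor. On the other hand,
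their errors are added linearly, while those of the truncation are added in squares. This is
why both steps are used.

\subsection{Approximation in the $\ell_p$ norm}

For general $p$ we analyze the truncation alone. Its factor becomes constant at $p=2$.

\begin{theorem}[truncation to rank $k$]\label{thm:p}
Let $1\le p\le2$ and $E\ne0$. Suppose that Condition B holds with $a^*$ and $b^*$ the row and
column sums of $(|E_{ij}|^p/\|E\|_p^p)$. Then
\[\|Z-L_k\|_p\le8(32k)^{2/p-1}\|E\|_p .\]
\end{theorem}

\section{Construction of feasible approximations}\label{sec:feasible}

It remains to satisfy Condition B without knowing $a^*$ and $b^*$. We do so by producing a short
list of candidates. Set $w^0={\bf1}\in\R^D$. Given $w^t$, let $(a^t,b^t)=w^t/|w^t|$, let
$\lambda^t=(\ell,\ell')\in\R^D$ be the scores (\ref{eq:trunc}) for these weights, and put
\begin{equation}\label{eq:w}
w^{t+1}=w^t+\frac{|w^t|}{2D}\Big(\lambda^t+\frac{4k}D\,{\bf1}\Big).
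\end{equation}

\begin{theorem}\label{thm:weights}
Let $T=\lceil D\log D/(4k)\rceil$. For every pair of probability vectors $a^*,b^*$ there is
$t\in\{0,\dots,T-1\}$ such that $(a^t,b^t)$ satisfies Condition B.
\end{theorem}

The proof is a potential argument of the kind familiar from multiplicative weights \citep{ahk}.
We need not identify the good index $t$, because the error of each candidate can be computed.

\medskip
\noindent\rule{\textwidth}{0.5pt}\\
{\bf Algorithm 1:} Rank $k$ approximation of $Z$ in the $\ell_p$ norm.\\[-2mm]
\rule{\textwidth}{0.5pt}\\
{\bf Step 1:} Compute the weights $(a^t,b^t)$, $0\le t<T$, by (\ref{eq:w}).\\
{\bf Step 2:} For each $t$, compute with these weights the matrix $\hat M_t=L(F_0)$ of
(\ref{eq:LF})--(\ref{eq:update}) if $p=1$, and the matrix $\hat M_t=L_k$ if $p>1$.\\
{\bf (Output):} The matrix $\hat M$ among the $\hat M_t$ that minimizes
$\|Z-\hat M_t\|_p$.\\[-2mm]
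\rule{\textwidth}{0.5pt}
\medskip

For Section \ref{sec:app} we also define $\mathcal D(Z)$ as the matrix $L_{2k}$ obtained with
$p=1$ and the weights $(a^t,b^t)$, $t<T$, for which $s_{2k}$ is smallest.

\begin{corollary}\label{cor:main}
For every $Z$, the output of Algorithm 1 has rank at most $k$, and the following hold.\\
(i) If $p=1$, then $\|Z-\hat M\|_1\le114\,k^{3/4}\,{\rm OPT}_1$.\\
(ii) If $1<p\le2$, then $\|Z-\hat M\|_p\le8(32k)^{2/p-1}\,{\rm OPT}_p$.\\
(iii) For every $M$ of rank at most $k$,
$\|\mathcal D(Z)-M\|_1\le116\sqrt k\,\|Z-M\|_\square$.
\end{corollary}

Algorithm 1 uses $T$ singular value decompositions and at most $Td_1\lceil\sqrt k\rceil$ linear
programs, each with $O(D)$ variables and constraints. It has no tuning parameter.

\section{Application: Matrix Completion without Incoherence}\label{sec:app}

Let $\mathcal M_k$ be the set of $d_1\times d_2$ matrices with rank at most $k$ and entries in
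$[-1,1]$, where $d_1,d_2\ge2$. For $M\in\mathcal M_k$ and $0\le\sigma\le1$, consider
\begin{equation}\label{eq:model}
X_t=M_{I_tJ_t}+\sigma\xi_t,\qquad Y_t={\bf1}[\tau_t\le X_t],\qquad t=1,\dots,m .
\end{equation}
In the {\it unquantized} scheme we observe $(I_t,J_t,X_t)$. In the {\it one-bit} scheme we
observe $(I_t,J_t,\tau_t,Y_t)$. One-bit completion was introduced by \citet{dpbw}. Designed
random thresholds, called dithers, are studied by \citet{cwnw} and \citet{eys}. For one-bit
measurements taken with dense random matrices, in place of single entries, errors of order
$1/m$ up to logarithms are obtained by \citet{cy}. For exact entries, \citet{kll} complete most
rows and columns without incoherence.

\cond{Condition C (on the sampling)}{The pairs $(I_t,J_t)$, the errors $\xi_t$ and the
thresholds $\tau_t$ form three independent i.i.d.\ sequences. The pairs are uniform,
$\Ex\xi_t=0$ and $\Ex|\xi_t|^3\le2$. The thresholds have a known density $q$, with
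$q(x)\ge c_q/(1+x^2)$ on an interval that contains $[-1,1]$ and the range of $X_t$, for a
constant $c_q>0$.}

This allows uniform thresholds with bounded noise, and Cauchy thresholds with Gaussian noise.

The estimator corrects a preliminary fit with fresh data, and repeats. Let
$R=\lfloor\log_2(m+1)\rfloor$ and take disjoint batches $\mathcal B_1,\dots,\mathcal B_R$ of
observations, of sizes $n_r=2^{r-1}$. Start from $M^0=0$. For $t\in\mathcal B_r$, write
$\mu_t=M^{r-1}_{I_tJ_t}$ and let
\begin{equation}\label{eq:psi}
\psi_t=X_t-\mu_t\quad\text{(unquantized)},\qquad
\psi_t=\frac{Y_t-{\bf1}[\tau_t\le\mu_t]}{q(\tau_t)}\quad\text{(one-bit)}.
\end{equation}
With $e_i$ the coordinate vectors and ${\rm clip}$ the entrywise projection on $[-1,1]$, set
\begin{equation}\label{eq:stage}
Z^r=M^{r-1}+\frac{d_1d_2}{n_r}\sum_{t\in\mathcal B_r}\psi_te_{I_t}e_{J_t}^T,\qquad
M^r={\rm clip}\,\mathcal D(Z^r).
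\end{equation}
The final estimate $M^R$ does not use $\sigma$ or the law of the noise. It is not constrained to
have rank $k$. Recall that $\delta=kD/m$, and define
\[\phi=\delta+\sigma\sqrt\delta\quad\text{(unquantized)},\qquad
\phi=\delta+\sqrt{\sigma\delta}\quad\text{(one-bit)}.\]

\begin{theorem}[rate of estimation]\label{thm:upper}
Under Condition C there is a constant $C$, depending only on $c_q$, such that in either scheme
\[\sup_{M\in\mathcal M_k}\frac{\Ex\|M^R-M\|_1}{d_1d_2}\le C(\phi\wedge1).\]
\end{theorem}

\begin{theorem}[minimax lower bound]\label{thm:lower}
Suppose that Condition C holds with standard normal errors, and that $m\le d_1d_2$. There is a
universal $c>0$ such that, in either scheme, every estimator $\hat M$ satisfies
\[\sup_{M\in\mathcal M_k}\frac{\Ex\|\hat M-M\|_1}{d_1d_2}\ge c(\phi\wedge1).\]
\end{theorem}

Thus, in the absence of noise, mean absolute error $\epsilon$ is reached with $O(kD/\epsilon)$
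observations, and one bit per observation is as useful as the exact entry, up to a constant. The
gain comes from the variance of $\psi_t$, which shrinks with the error of the preceding stage.
For $\sigma=0$ one stage turns an error $\epsilon$ into one of order $\sqrt{\delta\epsilon}$.
A recursion of this form is used to sharpen rates of change point estimators by \citet{km}, and
corrections from fresh batches are familiar from \citet{gross}.

\begin{thebibliography}{99}\small
\bibitem[Anderson et al.(2026)]{abh} P. Anderson, A. Bakshi and S. B. Hopkins. Entrywise
low-rank approximation and matrix $p\to q$ norms via global correlation rounding.
arXiv:2604.22699, 2026.
\bibitem[Arora et al.(2012)]{ahk} S. Arora, E. Hazan and S. Kale. The multiplicative weights
update method: a meta-algorithm and applications. {\it Theory of Computing}, 8, 2012.
\bibitem[Ban et al.(2019)]{ban} F. Ban, V. Bhattiprolu, K. Bringmann, P. Kolev, E. Lee and
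D. P. Woodruff. A PTAS for $\ell_p$-low rank approximation. {\it SODA}, 2019.
\bibitem[Boucheron et al.(2013)]{blm} S. Boucheron, G. Lugosi and P. Massart.
{\it Concentration Inequalities}. Oxford University Press, 2013.
\bibitem[Brooks et al.(2013)]{bdb} J. P. Brooks, J. H. Dul\'a and E. L. Boone. A pure
$L_1$-norm principal component analysis. {\it Comput. Statist. Data Anal.}, 61, 2013.
\bibitem[Chen et al.(2022)]{cwnw} J. Chen, C.-L. Wang, M. K. Ng and D. Wang. High dimensional
statistical estimation under uniformly dithered one-bit quantization. arXiv:2202.13157, 2022.
\bibitem[Chen and Yuan(2024)]{cy} J. Chen and M. Yuan. Optimal quantized compressed sensing via
projected gradient descent. arXiv preprint, 2024.
\bibitem[Chierichetti et al.(2017)]{cgk} F. Chierichetti, S. Gollapudi, R. Kumar, S. Lattanzi,
R. Panigrahy and D. P. Woodruff. Algorithms for $\ell_p$ low rank approximation. {\it ICML}, 2017.
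\bibitem[Cohen and Peng(2015)]{cp} M. B. Cohen and R. Peng. $\ell_p$ row sampling by Lewis
weights. {\it STOC}, 2015.
\bibitem[Davenport et al.(2014)]{dpbw} M. A. Davenport, Y. Plan, E. van den Berg and
M. Wootters. 1-bit matrix completion. {\it Information and Inference}, 3, 2014.
\bibitem[Demanet and Hand(2014)]{dh} L. Demanet and P. Hand. Scaling law for recovering the
sparsest element in a subspace. {\it Information and Inference}, 3, 2014.
\bibitem[Eamaz et al.(2023)]{eys} A. Eamaz, F. Yeganegi and M. Soltanalian. Matrix completion
from one-bit dither samples. arXiv:2310.03224, 2023.
\bibitem[Gillis and Vavasis(2018)]{gv} N. Gillis and S. A. Vavasis. On the complexity of robust
PCA and $\ell_1$-norm low-rank matrix approximation. {\it Math. Oper. Res.}, 43, 2018.
\bibitem[Gross(2011)]{gross} D. Gross. Recovering low-rank matrices from few coefficients in any
basis. {\it IEEE Trans. Inform. Theory}, 57, 2011.
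\bibitem[Gu\'edon and Vershynin(2016)]{guv} O. Gu\'edon and R. Vershynin. Community detection in
sparse networks via Grothendieck's inequality. {\it Probab. Theory Related Fields}, 165, 2016.
\bibitem[Jain and Orlitsky(2020)]{jo} A. Jain and A. Orlitsky. Linear-sample learning of
low-rank distributions. arXiv:2010.00064, 2020.
\bibitem[Kaul and Michailidis(2021)]{km} A. Kaul and G. Michailidis. Inference for change points
in high dimensional mean shift models. arXiv preprint, 2021.
\bibitem[Ke and Kanade(2005)]{ke} Q. Ke and T. Kanade. Robust $L_1$ norm factorization in the
presence of outliers and missing data by alternative convex programming. {\it CVPR}, 2005.
\bibitem[Kelner et al.(2023)]{kll} J. A. Kelner, J. Li, A. Liu, A. Sidford and K. Tian. Matrix
completion in almost-verification time. {\it FOCS}, 2023.
\bibitem[Koltchinskii et al.(2011)]{klt} V. Koltchinskii, K. Lounici and A. B. Tsybakov.
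Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion.
{\it Ann. Statist.}, 39, 2011.
\bibitem[Lewis(1978)]{lewis} D. R. Lewis. Finite dimensional subspaces of $L_p$.
{\it Studia Math.}, 63, 1978.
\bibitem[Mahankali and Woodruff(2021)]{mw} A. V. Mahankali and D. P. Woodruff. Optimal $\ell_1$
column subset selection and a fast PTAS for low rank approximation. {\it SODA}, 2021.
arXiv:2007.10307.
\bibitem[Markopoulos et al.(2014)]{mkp} P. P. Markopoulos, G. N. Karystinos and D. A. Pados.
Optimal algorithms for $L_1$-subspace signal processing. {\it IEEE Trans. Signal Process.}, 62,
2014.
\bibitem[Pisier(2012)]{pisier} G. Pisier. Grothendieck's theorem, past and present.
{\it Bull. Amer. Math. Soc.}, 49, 2012.
\bibitem[Song et al.(2017)]{swz} Z. Song, D. P. Woodruff and P. Zhong. Low rank approximation
with entrywise $\ell_1$-norm error. {\it STOC}, 2017.
\bibitem[Spielman et al.(2012)]{sww} D. A. Spielman, H. Wang and J. Wright. Exact recovery of
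sparsely-used dictionaries. {\it COLT}, 2012.
\bibitem[Woodruff and Yasuda(2023)]{wy} D. P. Woodruff and T. Yasuda. New subset selection
algorithms for low rank approximation: offline and online. {\it STOC}, 2023.
\end{thebibliography}

\clearpage
\section*{Supplementary materials}
\appendix

\section{Proofs of results in Sections \ref{sec:theory} and \ref{sec:feasible}}

We repeatedly pass from a weighted Frobenius norm to an entrywise norm. For any positive weights
$a,b$, not necessarily normalized, H\"older's inequality applied to
$\sum_{i,j}|\tilde G_{ij}|^p(a_ib_j)^{1-p/2}$ gives
\begin{equation}\label{eq:holder}
\|G\|_p\le(|a||b|)^\g\,\|A^{-\g}GB^{-\g}\|_F .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:trunc}]
(i) Let $G=L_{2k}-M=E-(Z-L_{2k})$, which has rank at most $3k$. Since
$\|\tilde Z-\tilde L_{2k}\|_\op\le s_{2k}\le32\eta$, Condition A and the Cauchy--Schwarz
inequality yield
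\[|x^TGy|\le\eta\|x\|_{(a^*)}\|y\|_{(b^*)}+32\eta\|x\|_{(a)}\|y\|_{(b)}
\le\eta\|x\|_{(\bar a)}\|y\|_{(\bar b)},\]
where $\bar a=a^*+32a$ and $\bar b=b^*+32b$. Hence
$\diag(\bar a)^{-1/2}G\diag(\bar b)^{-1/2}$ has operator norm at most $\eta$, and Frobenius norm
at most $\sqrt{3k}\,\eta$. As $|\bar a|,|\bar b|\le33$, (\ref{eq:holder}) gives
$\|G\|_1\le33\sqrt{3k}\,\eta\le58\sqrt k\,\eta$.

(ii) Fix $1\le j\le k$, and let $U$ and $V$ have the first $k+j$ left and right singular vectors
of $\tilde Z$ as columns. Since $\rank\tilde M\le k$, there are orthonormal
$z_1,\dots,z_j\in\R^{k+j}$ with $\tilde MVz_l=0$. For each $l$, by Condition A,
\[s_{k+j}\le(Uz_l)^T\tilde Z\,Vz_l=(Uz_l)^T\tilde E\,Vz_l
\le\frac\eta2\Big\{\sum_ia_i^*\frac{(Uz_l)_i^2}{a_i}+\sum_ib_i^*\frac{(Vz_l)_i^2}{b_i}\Big\}.\]
Bessel's inequality gives $\sum_l(Uz_l)_i^2\le\ell_i$ and $\sum_l(Vz_l)_i^2\le\ell_i'$. Summing
over $l$ and using Condition B, we get $js_{k+j}\le32k\eta$. In particular part (i) applies.
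Finally, by (\ref{eq:holder}),
\[\|L_{2k}-L_{k+h}\|_1\le\Big(\sum_{h<j\le k}s_{k+j}^2\Big)^{1/2}\le32k\eta/\sqrt h,\]
and the triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:refit}]
Note that $h\le k$. Fix $j\le h$. Completing $\hat f/\|\hat f\|_{(a)}$ to an orthonormal basis of
$F_j$ shows that $L(F_j)-L(F_{j-1})=A\hat f\hat f^TZ/\|\hat f\|_{(a)}^2$. Since
$\|A\hat f\|_1\le|a|^{1/2}\|\hat f\|_{(a)}\le\|\hat f\|_{(a)}$, we have
\begin{equation}\label{eq:ratio}
\|L(F_j)-L(F_{j-1})\|_1\le\frac{\|Z^T\hat f\|_1}{\|\hat f\|_{(a)}}
=\min_i\frac{\|Z^Tf^{(i)}\|_1}{\|f^{(i)}\|_{(a)}} .
\end{equation}

We first bound the denominators. Put $\rho_i=\ell_i/a_i$. Each $f\in F_h$ has the form
$A^{-1/2}\sum_{l\le k+h}c_lu_l$ with $\sum_lc_l^2=\|f\|_{(a)}^2$, so that
$f_i^2\le\rho_i\|f\|_{(a)}^2$. For every feasible program this gives
\begin{equation}\label{eq:denom}
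\|f^{(i)}\|_{(a)}\ge\rho_i^{-1/2}.
\end{equation}

For the numerators, consider $N=\{f\in F_j:M^Tf=0\}$. Its dimension is at least $j$, whatever
directions were deleted earlier. Applying Condition A to sign vectors $y$, we get
\begin{equation}\label{eq:null}
\|Z^Tf\|_1=\|E^Tf\|_1\le\eta\|f\|_{(a^*)},\qquad f\in N .
\end{equation}
If some nonzero $f\in N$ has $\|f\|_{(a^*)}=0$, then the program at any $i$ with $f_i\ne0$ has
value zero, and (\ref{eq:ratio}) vanishes. Otherwise choose $g_1,\dots,g_j\in N$ that are
orthonormal for $\langle\cdot,\cdot\rangle_{(a^*)}$, and let $\kappa_i=\sum_lg_{li}^2$. Then
$\sum_ia_i^*\kappa_i=j$, while $\sum_ia_i^*\rho_i\le64k$ by Condition B. Therefore some $i$
satisfies
\[\kappa_i>0\qquad\text{and}\qquad\rho_i/\kappa_i\le64k/j .\]
For this $i$, the vector $f=\kappa_i^{-1}\sum_lg_{li}g_l$ lies in $N$, with $f_i=1$ and
$\|f\|_{(a^*)}=\kappa_i^{-1/2}$. It is feasible for (\ref{eq:LP}), so (\ref{eq:null}) gives
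$\|Z^Tf^{(i)}\|_1\le\eta\kappa_i^{-1/2}$. Together with (\ref{eq:denom}), this bounds
(\ref{eq:ratio}) by $\eta(\rho_i/\kappa_i)^{1/2}\le8\eta\sqrt{k/j}$, which is the first claim.

Summing over $j$ gives $\|L_{k+h}-L(F_0)\|_1\le16\eta\sqrt{kh}$. By Theorem
\ref{thm:trunc}(ii) and $\sqrt k\le h\le2\sqrt k$,
\[\|L(F_0)-M\|_1\le\big(58+32+16\sqrt2\big)k^{3/4}\eta\le113\,k^{3/4}\eta.\qedhere\]
\end{proof}

The next lemma takes the place of Condition A for general $p$.

\begin{lemma}\label{lem:p}
Let $a^*,b^*$ be as in Theorem \ref{thm:p}, and let $a,b$ be any positive weights. Suppose that
$\|H\|_F\le1$ and $H_{ij}^2\le\lambda_i\lambda_j'$ for nonnegative vectors $\lambda,\lambda'$
with $\sum_ia_i^*\lambda_i/a_i+\sum_jb_j^*\lambda_j'/b_j\le2K$. Then
$|\langle A^{-\g}EB^{-\g},H\rangle|\le K^{2\g}\|E\|_p$.
\end{lemma}

\begin{proof}
Let $\pi_{ij}=|E_{ij}|^p/\|E\|_p^p$ and $\omega_{ij}=\{\lambda_i\lambda_j'/(a_ib_j)\}^{1/2}$. The
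inequality between geometric and arithmetic means gives $\sum\pi_{ij}\omega_{ij}\le K$. If $p'$
is the exponent conjugate to $p$, then $1-2\g=2/p'$, so the array $(|H_{ij}|^{1-2\g})$ has
$\ell_{p'}$ norm at most one. By H\"older's inequality,
\[|\langle A^{-\g}EB^{-\g},H\rangle|\le\sum_{i,j}|E_{ij}|\,\omega_{ij}^{2\g}|H_{ij}|^{1-2\g}
\le\|E\|_p\Big(\sum_{i,j}\pi_{ij}\omega_{ij}^{2\g p}\Big)^{1/p}.\]
Since $2\g p=2-p\in[0,1]$, Jensen's inequality bounds the last factor by $K^{2\g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
Put $\beta=(32k)^{2\g}\|E\|_p$, and let $U,V$ contain the first $2k$ singular vectors of
$\tilde Z$. If $\|W\|_F\le1$, then $H=UWV^T$ satisfies $H_{ij}^2\le\ell_i\ell_j'$. Lemma
\ref{lem:p} with $K=32k$ therefore gives $\|U^T\tilde EV\|_F\le\beta$. Now
$U^T\tilde ZV=\diag(s_1,\dots,s_{2k})$ and $U^T\tilde MV$ has rank at most $k$. By the
Eckart--Young theorem, $\sum_{k<l\le2k}s_l^2\le\beta^2$. Using (\ref{eq:holder}), we deduce
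\begin{equation}\label{eq:tail}
\|L_{2k}-L_k\|_p\le\beta\qquad\text{and}\qquad s_{2k}\le\beta/\sqrt k .
\end{equation}

Next let $G=L_{2k}-M=E-S$, where $S=Z-L_{2k}$. Let a bar denote the rescaling of a matrix by the
weights $\bar a=a+a^*$ and $\bar b=b+b^*$, in place of $a$ and $b$. As these weights are larger,
$\|\bar S\|_\op\le\|\tilde S\|_\op\le\beta/\sqrt k$. If $G\ne0$, put
$H=\bar G/\|\bar G\|_F$. It has rank at most $3k$, so its nuclear norm is at most $\sqrt{3k}$.
Also $H_{ij}^2\le\lambda_i\lambda_j'$, where $\lambda$ and $\lambda'$ are the diagonals of the
orthogonal projections on its column and row spaces, and $|\lambda|,|\lambda'|\le3k$. Since
$a^*\le\bar a$ and $b^*\le\bar b$, Lemma \ref{lem:p} applies to $\bar a,\bar b$ with $K=3k$. Thus
\[\|\bar G\|_F=\langle\bar E,H\rangle-\langle\bar S,H\rangle\le(1+\sqrt3)\beta .\]
By (\ref{eq:holder}) and $|\bar a|,|\bar b|\le2$, we get $\|G\|_p\le2(1+\sqrt3)\beta\le6\beta$.
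Combining this with (\ref{eq:tail}) gives $\|Z-L_k\|_p\le\|E\|_p+7\beta\le8\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
The entries of $\lambda^t$ lie in $[0,1]$ and sum to $4k$. Hence
$|w^{t+1}|=(1+4k/D)|w^t|$, and by induction $w_i^t\ge|w^t|/(2D)$ for all $i$ and $t$. It follows
that $x_i^t=|w^t|\lambda_i^t/(2Dw_i^t)$ lies in $[0,1]$, and
\[\log(w_i^{t+1}/w_i^t)\ge\log(1+x_i^t)\ge x_i^t/2 .\]
Let $w^*=(a^*,b^*)/2$ and $\Psi_t=\sum_iw_i^*\log w_i^t$. Let $\Lambda_t$ be the left side of
Condition B at $(a^t,b^t)$, so that $\sum_iw_i^*x_i^t=\Lambda_t/(4D)$. Since $\Psi_0=0$,
\[\frac1{8D}\sum_{t<T}\Lambda_t\le\Psi_T\le\log|w^T|\le\log D+\frac{4kT}D\le\frac{8kT}D .\]
Therefore $\min_{t<T}\Lambda_t\le64k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (i), let $M$ attain ${\rm OPT}_1$. Condition A holds with $\eta={\rm OPT}_1$. At the index $t$
given by Theorem \ref{thm:weights}, Theorem \ref{thm:refit} yields
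$\|Z-\hat M_t\|_1\le(1+113k^{3/4})\eta$. Part (ii) follows in the same way from Theorem
\ref{thm:p}, noting that $L_k=Z$ if ${\rm OPT}_p=0$. For (iii), Condition A holds with
$\eta=2\|Z-M\|_\square$. By Theorems \ref{thm:weights} and \ref{thm:trunc}(ii), some candidate
has $s_{2k}\le32\eta$. So does the selected candidate, and Theorem \ref{thm:trunc}(i) applies.
\end{proof}

\section{Proofs of results in Section \ref{sec:app}}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The constants $C_1,C_2,\dots$ below depend only on $c_q$. Let $v=\sigma^2$ in the unquantized
scheme and $v=\sigma$ in the one-bit scheme, so that $\phi=\delta+\sqrt{v\delta}$.

Condition on the batches preceding $\mathcal B_r$. Take $t\in\mathcal B_r$, condition also on
$(I_t,J_t)$, and write $\Delta=M_{I_tJ_t}-\mu_t\in[-2,2]$. We claim that
\begin{equation}\label{eq:mom}
\Ex\psi_t=\Delta\qquad\text{and}\qquad\Ex\psi_t^2\le C_1(|\Delta|+v).
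\end{equation}
In the unquantized scheme this follows from $\psi_t=\Delta+\sigma\xi_t$. In the one-bit scheme,
integrating over $\tau_t$ gives $\Ex(\psi_t\mid X_t)=X_t-\mu_t$ and
\[\Ex(\psi_t^2\mid X_t)=\Big|\int_{\mu_t}^{X_t}\frac{dx}{q(x)}\Big|
\le c_q^{-1}\big(|\Delta|+\sigma|\xi_t|\big)\big(3+2\xi_t^2\big),\]
because $|x|\le1+|\xi_t|$ on the range of integration. Condition C now gives (\ref{eq:mom}).

Consequently, given the earlier batches, $Z^r$ has mean $M$, and the second moment of $\psi_t$ is
at most $C_1\{\|M^{r-1}-M\|_1/(d_1d_2)+v\}$. Let $\epsilon_r=\Ex\|M^r-M\|_1/(d_1d_2)$ and
$\delta_r=kD/n_r$. Clipping does not increase the error. Corollary \ref{cor:main}(iii), Lemma
\ref{lem:dev} and Jensen's inequality thus give
\[\epsilon_r\le C_2\sqrt{\delta_r(\epsilon_{r-1}+v)}
\le\tfrac14\epsilon_{r-1}+C_3\big(\delta_r+\sqrt{v\delta_r}\big).\]
Since $n_R\ge m/4$, we have $\delta_r\le2^{R-r+2}\delta$. As $\epsilon_0\le1$, iteration yields
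\[\epsilon_R\le4^{-R}+C_3\,\phi\sum_{r\le R}4^{r-R}\,2^{R-r+2}\le4^{-R}+8C_3\phi .\]
Finally $4^{-R}\le4/(m+1)^2\le\delta$, and $\epsilon_R\le2$ in all cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By transposing, assume $d_1\ge d_2$. Let $1\le h\le d_2/k$ be an integer. Draw a $d_1\times k$
array of independent uniform variables on $[-1,1]$, and form $M\in\mathcal M_k$ by repeating each
of its columns $h$ times and appending zero columns. Fix one variable $\theta$ of the array and
reveal all the others. Let $P_\theta$ be the law of the data. The expected number of observations
falling on the $h$ copies of $\theta$ is $\nu=mh/(d_1d_2)$. For any estimator $\hat\theta$ and any
$0<u\le1$,
\begin{align*}
\frac12\int_{-1}^1\Ex_\theta|\hat\theta-\theta|\,d\theta
&\ge\frac14\int_{-1}^0\big\{\Ex_\theta|\hat\theta-\theta|
+\Ex_{\theta+u}|\hat\theta-\theta-u|\big\}\,d\theta\\
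&\ge\frac u4\int_{-1}^0\big\{1-{\rm TV}(P_\theta,P_{\theta+u})\big\}\,d\theta .
\end{align*}
The array occupies a fraction $hk/d_2$ of the entries of $M$. Hence the minimax risk is at least
\begin{equation}\label{eq:bayes}
\frac{hk}{d_2}\cdot\frac u{16}\qquad\text{whenever}\qquad
\int_{-1}^0{\rm TV}(P_\theta,P_{\theta+u})\,d\theta\le\frac34 .
\end{equation}

First take $h=\lfloor d_2/k\rfloor\wedge\lfloor d_1d_2/m\rfloor$ and $u=1$. Then
$x=h/(d_1d_2)$ is at most $1/m$ and at most $1/2$. No copy of $\theta$ is observed with
probability $(1-x)^m\ge(1-x)^{1/x}\ge1/4$, so ${\rm TV}\le3/4$. Also
$hk/d_2\ge\frac12\{1\wedge(kd_1/m)\}\ge\frac14(1\wedge\delta)$. By (\ref{eq:bayes}), the risk is
at least $(1\wedge\delta)/64$ in both schemes.

Now let $\sigma>0$ and $h=\lfloor d_2/k\rfloor$, so that $hk/d_2\ge1/2$ and $\nu\le2/\delta$. In
the unquantized scheme the Kullback--Leibler divergence between $P_\theta$ and $P_{\theta+u}$ is
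$\nu u^2/(2\sigma^2)$. For $u=1\wedge(\sigma\sqrt\delta/2)$ it is at most $1/4$, and
(\ref{eq:bayes}) applies by Pinsker's inequality.

In the one-bit scheme, an observation of $\theta$ at threshold $\tau$ is Bernoulli with mean
$\Phi\{(\theta-\tau)/\sigma\}$, where $\Phi$ is the standard normal distribution function. Its
Fisher information $\mathcal I_\tau(\theta)$ satisfies
\[\int_\R\mathcal I_\tau(\theta)\,d\theta=\frac{c_0}\sigma,\qquad\text{where}\quad
c_0=\int_\R\frac{(\Phi')^2}{\Phi(1-\Phi)}<\infty .\]
Write $\mathcal H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. By the Cauchy--Schwarz inequality,
$\mathcal H^2$ between the Bernoulli laws at $\theta$ and $\theta+u$ is at most
$(u/4)\int_\theta^{\theta+u}\mathcal I_\tau$. Since $\mathcal H^2$ is subadditive over independent
observations,
\[\int_{-1}^0\mathcal H^2(P_\theta,P_{\theta+u})\,d\theta\le\frac{c_0\nu u^2}{4\sigma}\le\frac14
\qquad\text{for}\quad u=1\wedge\sqrt{\sigma\delta/(2c_0)} .\]
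As ${\rm TV}\le\mathcal H$, (\ref{eq:bayes}) applies again. In each scheme, the larger of the two
lower bounds is at least $c(\phi\wedge1)$.
\end{proof}

\section{Deviation bound and auxiliary results}

The cut norm of a sparse random matrix carries no logarithmic factor. This fact is combined with
Grothendieck's inequality by \citet{guv}. We need the following form of it.

\begin{lemma}\label{lem:dev}
Let $(I_t,J_t,\psi_t)$, $t\le n$, be i.i.d., and let $G=\sum_t\psi_te_{I_t}e_{J_t}^T$. Then
\[\Ex\|G-\Ex G\|_\square\le3\big(nD\,\Ex\psi_1^2\big)^{1/2}.\]
\end{lemma}

\begin{proof}
Let $\varepsilon_t$ be independent random signs. By symmetrization, the left side is at most
$2\,\Ex\max_{x,y}\sum_t\varepsilon_t\psi_tx_{I_t}y_{J_t}$, where the maximum is over $2^D$ pairs of
sign vectors. Given the sample, each sum is subgaussian with variance proxy $\sum_t\psi_t^2$. The
conditional expectation of the maximum is therefore at most $(2D\log2\,\sum_t\psi_t^2)^{1/2}$
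\citep[Section 2.5]{blm}. Jensen's inequality finishes the proof.
\end{proof}

Finally, we state the factorization form of Grothendieck's theorem; see \citet[Section
2]{pisier}.

\begin{theorem}[Grothendieck]\label{thm:groth}
There is a constant $K_G<2$ with the following property. For every real matrix $E$ there are
probability vectors $a^*$ and $b^*$ such that
$|x^TEy|\le K_G\|E\|_\square\|x\|_{(a^*)}\|y\|_{(b^*)}$ for all real vectors $x$ and $y$.
\end{theorem}

\end{document}
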